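\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\qedm}{\rule{1.5mm}{3mm}}
\newcommand{\pf}[1]{\medskip\noindent\underline{#1}:}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\newcommand{\ip}[1]{\langle#1\rangle}
\numberwithin{equation}{section}

\begin{document}

\noindent
{\Large\bf A converse to Lieb-Schultz-Mattis type theorems:\\ existence of featureless paramagnets}
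\par\bigskip

\begin{quote}
\small
For any space group in any dimension, and any arrangement of quantum spins of trivial lattice homotopy class, we construct a finite-range Hamiltonian with a unique gapped ground state and no topological order.
The Hamiltonian acts on the given spins alone, and is invariant under the space group, all spin rotations, and time reversal.
This proves the existence of featureless paramagnets for spin $1/2$ on the honeycomb lattice and for spin $1$ on the square lattice.
The starting point is the identity for edge indices due to Ogata, Tachikawa, and Tasaki, which we use as a rule for building states.
In one and two dimensions we also prove that the condition on the spins is necessary.
\end{quote}

\tableofcontents
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}
\label{s:intro}
The Lieb-Schultz-Mattis theorem \cite{LSM} and its descendants \cite{O,H,WPVZ,OTT} show that some arrangements of spins admit no \emph{featureless paramagnet}, that is, no gapped ground state which preserves all symmetries and has no topological order.
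Po, Watanabe, Jian, and Zaletel \cite{PWJZ} proposed that all such obstructions are accounted for by one invariant, the lattice homotopy class; see also \cite{ET}.
To know that no further obstruction exists, one has to construct a featureless paramagnet whenever this class is trivial.

If the local Hilbert spaces may be enlarged, products of valence bonds will do.
The problem is to use only the spins that are given.
This restriction can matter, since some obstructions are known to disappear when degrees of freedom are added \cite{EPW}.
The construction of Affleck, Kennedy, Lieb, and Tasaki \cite{AKLT} ties the spin to the coordination number.
It needs $S=3/2$ on the honeycomb lattice, where the gap has been established with computer assistance \cite{LSW,PW}, and $S=2$ on the square lattice.

The problem for smaller spins was raised by Kimchi, Parameswaran, Turner, Wang, and Vishwanath \cite{KPTWV} for U(1) symmetry, and by Jian and Zaletel \cite{JZ} for SO(3) symmetry.
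The two standard cases are spin $1/2$ on the honeycomb lattice and spin $1$ on the square lattice.
Candidate wave functions, supported by numerical evidence, were given for the latter in \cite{JZ} and for the former by Kim et al.\ \cite{Kim}.
Grover \cite{Grover} recently proved exponential decay of correlations in the state of \cite{JZ}, leaving open the gap of a parent Hamiltonian.
To our knowledge no fully symmetric Hamiltonian has been proved to have a unique gapped ground state in either case.

\medskip

In the present work we solve the existence problem for all space groups and all values of the spins.
See Theorem~\ref{T:exist}.
Ogata, Tachikawa, and Tasaki \cite{OTT} derived no-go theorems for chains from the fact that the projective class of a site is the difference of two edge indices.
We use this identity in the opposite direction.
A symmetric solution of it allows us to cut the lattice, by a local rule, into large random tiles of integer total spin.
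A superposition of singlets on these tiles then approximates the ground state that we want.

We also prove in Theorem~\ref{T:nec} that in dimensions $d\le2$ a featureless paramagnet exists only if the class is trivial.
This direction was obtained in \cite{PWJZ} under a physical assumption called degeneracy localization, and a related obstruction in terms of an anomaly index appears in \cite{YK}.
We include a proof so as to have an exact criterion.
Our main contribution is the existence theorem.

\paragraph{Two classes of examples}
We state two special cases.
Both Hamiltonians below have exactly one infinite-volume ground state, and a non-degenerate ground state with a uniform gap on every large torus.
The ground state is short-range entangled.
See Definition~\ref{D:feat}.

\begin{corollary}\label{C:honey}
For spin $1/2$ on the honeycomb lattice there is a finite-range Hamiltonian with a unique gapped ground state which is invariant under all lattice symmetries, all spin rotations, and time reversal.
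\end{corollary}

Read as a model of hard-core bosons, this is also a featureless Mott insulator at half filling, as sought in \cite{KPTWV}.

\begin{corollary}\label{C:int}
The same holds for integer spins on any periodic lattice in any dimension, and in particular for spin $1$ on the square lattice.
\end{corollary}

\section{Outline of the argument}
\label{s:outline}

\paragraph*{Edge indices as an equation}
Let $c_x\in\bbZ_2$ be $1$ if the spin at $x$ is half-odd-integral and $0$ otherwise.
It is shown in \cite{OTT} that a symmetric pure split state of a chain assigns an index to each cut, and that $c_x$ is the sum of the indices of the two cuts next to $x$.
In any dimension one may write down the equation
\begin{equation}
c_x=\sum_y\sigma_{xy}\pmod 2,\qquad \sigma_{xy}=\sigma_{yx}\in\bbZ_2 .
\label{e:div}
\end{equation}
The two no-go theorems of \cite{OTT} apply when it has no symmetric solution.
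Our hypothesis is that it has one.
Summing \eqref{e:div} over a region gives an equation of the same form.
It therefore survives any coarse graining, including a random one.

\paragraph*{From a solution to a Hamiltonian}
We scatter rare markers at random and form their Voronoi cells.
Whenever the coarse-grained index between two cells is $1$, one cell hands a half-odd spin to the other.
By \eqref{e:div} each resulting tile has integer total spin, so we can put a singlet on it.
Any one tiling breaks the lattice symmetry.
We restore it by superposing all marker configurations, in the manner of Rokhsar and Kivelson \cite{RK}.

At first the markers are stored in auxiliary qubits.
A large tile has so many singlets that we can make the marker configuration readable from the spins, and a local circuit can then reset the qubits.
This step adapts the marker method of symbolic dynamics \cite{Kr,Li}.

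The construction fails in rare regions, for example where there are no markers.
The resulting state is thus only approximately symmetric.
However, the error is small even in balls larger than the range of the circuit.
We show that in this situation one may average a parent Hamiltonian over the symmetry group, and decouple the qubits exactly, without closing the gap.

\section{Setting and main results}
\label{s:setting}

\paragraph*{Spins and symmetry}
Let $\Gamma$ be a space group, i.e., a discrete cocompact group of isometries of $\bbR^d$, with translation lattice $L$.
Let $\Lambda\ne\emptyset$ be a finite union of $\Gamma$-orbits.
Each $x\in\Lambda$ carries one spin $S_x\in\{\frac12,1,\frac32,\ldots\}$, constant on orbits.
We put $c_x=2S_x\bmod2$, and $c_x=0$ for $x\notin\Lambda$.
The group $\Gamma$ permutes the sites, and the group $G$ generated by global spin rotations and time reversal $\Theta$ acts on site.
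A \emph{symmetric Hamiltonian} is a formal sum
\begin{equation}
H=\sum_{g\in\Gamma}g(h),
\label{e:H}
\end{equation}
where $h$ is a self-adjoint $G$-invariant operator on finitely many spins.

Fix a point $p$ with trivial stabilizer.
We identify $g\in\Gamma$ with the point $gp$, and write $B(z,r)$ for a closed ball.
A \emph{torus} is $\bbT=\bbR^d/L'$ with $L'\subset L$ of finite index.
Its \emph{girth} is the length of a shortest nonzero vector of $L'$.
If the girth is large, \eqref{e:H} defines an operator $H_\bbT$.

\paragraph*{Featureless paramagnets}
An operator is \emph{localized at} $x$ if, for all $q$ and $r\ge1$, it is within $C_qr^{-q}$ of an operator supported in $B(x,r)$.
A unitary on a torus is \emph{quasi-local} if it is the time-one evolution under a Hamiltonian $\sum_xO_x(t)$, with $O_x(t)$ bounded and localized at $x$.
All bounds here are required to be uniform in $x$, $t$, and the torus.
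A \emph{ground state} of $H$ is a state $\omega$ of the infinite system with $\omega(A^*[H,A])\ge0$ for all local $A$.

\begin{definition}\label{D:feat}
A symmetric Hamiltonian is featureless if the following hold for some $\Delta>0$.
\begin{itemize}
\item[\rm(F1)] It has exactly one ground state $\omega$, and for all local $A$
\begin{equation}
\omega(A^*[H,A])\ge\Delta\bigl(\omega(A^*A)-|\omega(A)|^2\bigr).
\label{e:gap}
\end{equation}
\item[\rm(F2)] On every torus of large girth, $H_\bbT$ has a non-degenerate ground state $\psi_\bbT$ with gap at least $\Delta$.
\item[\rm(F3)] After auxiliary qubits are placed on finitely many $\Gamma$-orbits, one has $\psi_\bbT\otimes\ket{0\cdots0}=\cU\Omega$ with $\cU$ quasi-local and $\Omega$ a product vector.
\end{itemize}
\end{definition}
Condition (F3) is the usual notion of short-range entanglement.
The qubits do not occur in $H$.

\paragraph*{The condition on the spins}
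\begin{definition}\label{D:bal}
The arrangement of spins is balanced if there is a $\Gamma$-invariant graph $\cG$, with vertices in $\bbR^d$ and finitely many orbits of edges, such that $\deg x=c_x\pmod2$ for every $x\in\bbR^d$.
\end{definition}
This says that \eqref{e:div} has a symmetric solution of finite range.
It is a restatement of triviality of the lattice homotopy class \cite{PWJZ}.
Indeed, a symmetric motion that annihilates the half-odd spins in pairs traces out such a graph, and the edges of such a graph prescribe such a motion.

\begin{theorem}\label{T:exist}
In any dimension, every balanced arrangement of spins has a featureless Hamiltonian.
\end{theorem}

\begin{theorem}\label{T:nec}
For $d=1,2$, a featureless Hamiltonian exists if and only if the arrangement is balanced.
\end{theorem}

\section{Almost symmetric circuits and the proofs of theorems}
\label{s:main}

\paragraph*{Key lemmas}
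Place one auxiliary qubit at each $g\in\Gamma$.
Spin rotations act trivially on the qubits, and $\Theta$ acts by complex conjugation.
For an operator $O$ on spins and qubits, let $O_0$ be the spin operator obtained by taking the expectation value in the state with all qubits equal to $\ket0$.
A circuit $U$ has \emph{spread} $R$ if conjugation by $U$ or $U^*$ enlarges supports by at most the distance $R$.

\begin{lemma}\label{L:circuit}
Suppose that the arrangement is balanced, and let $\varepsilon>0$.
For arbitrarily large $R$ there is a linear functional $\Phi$ on the spin operators in $B(p,5R)$ with the following properties.
\begin{itemize}
\item[\rm(i)] $\Phi(s(A))=\Phi(A)\in\bbR$ for all $s\in G$ and self-adjoint $A$.
\item[\rm(ii)] On each torus of girth at least $100R$ there are a product vector $\Omega$ and a circuit $U$ of spread $R$, whose depth and gate diameters are at most $R$, such that
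\begin{equation}
\bigl|\ip{U\Omega,g(O)\,U\Omega}-\Phi(O_0)\bigr|\le\varepsilon\|O\|
\label{e:approx}
\end{equation}
for all $g\in\Gamma$ and all operators $O$ on the spins and qubits in $B(p,5R)$.
\end{itemize}
\end{lemma}

The next lemma is a stability statement.
We need its threshold to be independent of the local dimensions.

\begin{lemma}\label{L:stab}
For each $\kappa\ge1$ there is $\delta=\delta(\kappa,d)>0$ with the following property.
Let $J$ be a subset of a flat $d$-torus whose points are at distance at least $1$ from each other.
Let each $j\in J$ carry a finite-dimensional Hilbert space with a unit vector $\Omega_j$, and put $\Omega=\bigotimes_j\Omega_j$ and $Q_j=1-\ket{\Omega_j}\bra{\Omega_j}$.
Let $H=\sum_jh_j$, where $h_j$ is supported in $B(j,\kappa)$ and
\begin{equation}
0\le h_j\le\kappa,\qquad h_j\ge Q_j-\delta,\qquad\ip{\Omega,h_j\Omega}\le\delta .
\label{e:hyp}
\end{equation}
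\begin{itemize}
\item[\rm(i)] $H$ has a non-degenerate ground state $V\Omega$ with gap at least $1/2$. Here $V$ is quasi-local, with constants depending only on $\kappa$ and $d$.
\item[\rm(ii)] For all $r_0,\zeta>0$ there is $r'=r'(r_0,\zeta,\kappa,d)$ such that the following holds for any point $z$. If a state $\rho$ satisfies $\rho(A^*[H,A])\ge0$ for all $A$ supported in $B(z,r')$, then $|\rho(O)-\ip{V\Omega,OV\Omega}|\le\zeta\|O\|$ for all $O$ supported in $B(z,r_0)$.
\end{itemize}
\end{lemma}

The last two lemmas are used only for Theorem~\ref{T:nec}.

\begin{lemma}\label{L:cyl}
Let $d\le2$, and suppose that a featureless Hamiltonian exists.
\begin{itemize}
\item[\rm(a)] A primitive cell of $L$ contains an even number of half-odd spins. If $\Gamma$ is the wallpaper group $pg$, the number of $\Gamma$-orbits of half-odd spins is even.
\item[\rm(b)] For $d=2$, each mirror line carries an even number of half-odd spins per period. For $d=1$, no mirror point carries a half-odd spin.
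\end{itemize}
\end{lemma}

\begin{lemma}\label{L:rot}
Let $d=2$, and suppose that a featureless Hamiltonian exists.
Then no half-odd spin lies at the center of a $\pi$-rotation in $\Gamma$.
\end{lemma}

Lemmas~\ref{L:circuit} and \ref{L:cyl} are proved in section~\ref{s:lemmas}, and Lemmas~\ref{L:stab} and \ref{L:rot} in Appendices~\ref{a:stab} and \ref{a:rot}.

\paragraph*{Proof of Theorem~\ref{T:exist}}
Apply Lemma~\ref{L:circuit} with $R$ large and with $\varepsilon$ to be fixed below.
Choose one reference torus, with circuit $U^\circ$ and product vector $\Omega^\circ$.
Let $\Pi$ project the sites of $B(p,4R)$ onto $\Omega^\circ$, and put $q=U^\circ(1-\Pi)U^{\circ*}$.
This projection is supported in $B(p,5R)$, and we regard it as an operator of the infinite system.
By \eqref{e:approx}, $\Phi(q_0)\le\varepsilon$.
Our Hamiltonian is \eqref{e:H} with the Haar average
\begin{equation}
h=\int_Gs(q_0)\,ds .
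\end{equation}
It is symmetric, has finite range, and acts on the spins only.

Let $E$ project all qubits of $B(p,5R)$ onto $\ket0$, and put
\begin{equation}
\hat h=h+1-E,\qquad\hat H=\sum_gg(\hat h)=H+H_{\rm aux}.
\end{equation}
Here $H_{\rm aux}$ acts on the qubits only, and its ground state is $\ket{0\cdots0}$.

Now take any torus of girth at least $100R$, with its own $U$ and $\Omega$.
Since $0\le\hat h\le2$ and $\Phi(\hat h_0)=\Phi(q_0)$, we have
\begin{equation}
\ip{U\Omega,g(\hat h)\,U\Omega}\le3\varepsilon .
\label{e:small}
\end{equation}
Choose a maximal $R$-separated set $\{z_j\}$ in the torus, and divide the sites into blocks by assigning each site to a nearest $z_j$.
Block $j$ lies in $B(z_j,R)$.
It contains between $bR^d$ and $b'R^d$ qubits, where $0<b\le b'$ do not depend on $R$ or $\varepsilon$.
Let $1-Q_j$ project block $j$ onto $\Omega$.
We claim that
\begin{equation}
UQ_jU^*\le4g(\hat h)+4\varepsilon\qquad\text{for every $g$ in block $j$.}
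\label{e:dom}
\end{equation}

Let $s\in G$ and $O=s^{-1}g^{-1}(UQ_jU^*)$.
This is a projection supported in $B(p,3R)$.
By \eqref{e:approx} and the invariance of $\Phi$ we have $\Phi(O_0)\le\varepsilon$.
Hence $O$ has expectation value at most $2\varepsilon$ in $U^\circ\Omega^\circ$.
As $U^{\circ*}OU^\circ$ is supported in $B(p,4R)$, it follows that $(1-q)O(1-q)\le2\varepsilon$.
For $X\ge0$ and a projection $P$ one has $X\le2PXP+2(1-P)X(1-P)$.
Using this twice, together with $EqE=q_0E\le q_0$, we get
\begin{equation}
O\le2q+4\varepsilon\le4q_0+4(1-E)+4\varepsilon .
\end{equation}
Applying $gs$ and averaging over $s$ gives \eqref{e:dom}.

Put $\lambda=4/(bR^d)$ and $h_j=\lambda\sum_{g\in\text{block }j}U^*g(\hat h)U$, so that $\sum_jh_j=\lambda U^*\hat H_\bbT U$.
The operator $h_j$ acts on the blocks $i$ with $|z_i-z_j|\le8R$.
By \eqref{e:small} and \eqref{e:dom},
\begin{equation}
0\le h_j\le8b'/b,\qquad h_j\ge Q_j-4\varepsilon,\qquad\ip{\Omega,h_j\Omega}\le12\varepsilon b'/b .
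\end{equation}
Regard the blocks as sites and measure lengths in units of $R$.
The constant $\kappa=8b'/b$ is independent of $R$, so we may fix $\varepsilon$ such that \eqref{e:hyp} holds.
By Lemma~\ref{L:stab}~(i), $\hat H_\bbT$ has the non-degenerate ground state $UV\Omega$, with gap at least $\Delta=1/(2\lambda)$.
Since $H$ and $H_{\rm aux}$ act on different tensor factors, this proves (F2).
It also gives $UV\Omega=\psi_\bbT\otimes\ket{0\cdots0}$, which is (F3).

Finally, let $\omega$ be any ground state of $H$; at least one exists by compactness.
Its product with the state $\ket{0\cdots0}$ is a ground state of $\hat H$.
On a torus of girth $\ell$, choose a state $\rho$ that agrees with this product on $B(p,\ell/3)$.
Then $\rho(U\,\cdot\,U^*)$ satisfies the hypothesis of Lemma~\ref{L:stab}~(ii), with $r'\to\infty$ as $\ell\to\infty$.
Therefore $\omega(A)=\lim_{\ell\to\infty}\ip{\psi_\bbT,A\psi_\bbT}$ for every local $A$.
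Thus $\omega$ is unique, and \eqref{e:gap} follows from (F2).~\qedm

\paragraph*{Proof of Theorem~\ref{T:nec}}
Assume that a featureless Hamiltonian exists.
Consider invariant $\bbZ_2$-valued functions on $\bbR^d$ modulo the degree functions of invariant graphs with finitely many orbits of edges.
Let $[x]$ be the class of the indicator function of $\Gamma x$.
We must show that the sum of $[x]$ over the orbits of half-odd spins is zero.
If the stabilizers satisfy $\Gamma_x\subset\Gamma_y$, the edges $\{\gamma x,\gamma y\}$ with $\gamma\in\Gamma/\Gamma_x$, counted modulo $2$, show that
\begin{equation}
[x]=|\Gamma_y/\Gamma_x|\,[y].
\label{e:rel}
\end{equation}
In particular $[p]=0$ if $\Gamma$ contains a reflection or a $\pi$-rotation.
For $d=1$ the claim now follows from Lemma~\ref{L:cyl}.

Let $d=2$.
By Lemma~\ref{L:rot}, the stabilizer of a half-odd spin $x$ is a rotation group of order $1$ or $3$, or a reflection group of order $2$ or $6$.
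In the first case $[x]=[p]$ by \eqref{e:rel}.
In the second case $[x]$ equals the class $[\ell]$ of a generic point on any mirror $\ell$ through $x$.

Suppose that $\Gamma$ has no reflection.
If it has a $\pi$-rotation, we are done.
Otherwise it is $p1$, $p3$, or $pg$.
The number of half-odd orbits is then even by Lemma~\ref{L:cyl}~(a), since an orbit of $p1$ or $p3$ has an odd number of points per cell.

If $\Gamma$ has a reflection, only the orbits on mirrors contribute. There are three cases.
\begin{itemize}
\item In $pm$, $cm$, and $pmg$ all mirrors are parallel. Two points of a mirror lie in the same orbit only if they differ by a period. Thus Lemma~\ref{L:cyl}~(b) gives the claim.
\item In $p3m1$ and $p31m$, mirrors cross at points with stabilizer of order $6$, so all the classes $[\ell]$ agree. An orbit has $6/|\Gamma_x|$ points per cell, and this number is odd exactly for the orbits on mirrors. Thus Lemma~\ref{L:cyl}~(a) gives the claim.
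\item In $pmm$, $cmm$, $p4m$, $p4g$, and $p6m$, each mirror meets a perpendicular one, so $[\ell]=0$ by \eqref{e:rel}.
\end{itemize}
The opposite implication is Theorem~\ref{T:exist}.~\qedm

\paragraph*{Proof of the corollaries}
For Corollary~\ref{C:honey} let $\cG$ be the honeycomb graph, in which every site has degree three.
For Corollary~\ref{C:int} let $\cG$ have no edges.~\qedm

\section{Proof of Lemmas}
\label{s:lemmas}

\noindent\underline{Proof of Lemma~\ref{L:circuit}}:
Let $n$ be a large integer, and put $m=n^4$ and $R=m^{d+2}$.
The positive constants $c,C$ do not depend on $n$.
If all spins are integers, we take $\cG$ to have no edges.

\paragraph*{Step 1: A template}
Choose a basis of $L$ with first vector $e$.
Choose $t:\Lambda\to\bbZ$ such that $t(x+v)-t(x)$ is the first coordinate of $v$ for all $v\in L$.
A \emph{bond} is a pair $\{x,x+e\}$ with $t(x)\equiv0$, or a pair $\{x,x+2e\}$ with $t(x)\equiv2\pmod5$.
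Bonds are disjoint and join equal spins.
The remaining sites, with $t(x)\equiv3$, are called \emph{spare}.
By periodicity, a ball of large radius $r$ contains at least $cr^d$ bonds of each kind, and at least $cr^d$ spare sites of each spin value that occurs.

We claim that there is a set $F\subset\Lambda\cap B(p,n^2)$, the \emph{flag}, with the following property.
\begin{itemize}
\item[($*$)] If $\gamma\in\Gamma$ satisfies $0<|\gamma p-p|\le m$, and $\mathcal B\subset B(\gamma p,n^2)$ is a ball of radius $n/4$, then some bond is contained in $\mathcal B\cap\gamma F$ and is disjoint from $F$.
\end{itemize}
Put each site of $B(p,n^2)$ into $F$ independently with probability $1/2$.
It suffices to treat balls of radius $n/5$ centered on $\Gamma p$, so there are only polynomially many pairs $(\gamma,\mathcal B)$.
Fix one of them.

At least $cn^d$ bonds $\beta\subset\mathcal B$ are disjoint from $\gamma^{-1}\beta$.
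Indeed, if $\gamma$ is a translation, this holds for all bonds of one of the two kinds.
Otherwise each exceptional bond contains a site $x$ with $\gamma x-x\in\{0,\pm e,\pm2e\}$.
Such sites lie on five proper affine subspaces, so $\mathcal B$ contains at most $Cn^{d-1}$ of them.

Each site belongs to at most two of the sets $\beta\cup\gamma^{-1}\beta$.
We may therefore select $cn^d$ of our bonds for which these sets are disjoint.
For the selected bonds, the events that $\gamma^{-1}\beta\subset F$ and $\beta\cap F=\emptyset$ are independent, and each has probability at least $1/16$.
All of them fail with probability at most $(15/16)^{cn^d}$.
A union bound proves the claim, and we fix such an $F$.

The shell $n^2<|x-p|\le n^3/2$ contains at least $cn^{3d}$ spare sites of each spin value.
Among them we fix two disjoint sets.
The first is a list $k_1,k_2,\ldots$ of $n^{2d}$ half-odd spins, omitted if there are no such spins.
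The second is the \emph{memory} $M$, which consists of $4\lceil n^{5d/2}\rceil$ equal spins.

Call a vector \emph{neutral} if it is a singlet fixed by $\Theta$.
On a set of sites with integer total spin we have $\Theta^2=1$.
Hence every $\Theta$-invariant space of singlets has an orthonormal basis of neutral vectors.
Four equal spins have at least two singlets, so $M$ has at least $2^{n^{5d/2}}$ of them.
The number of sets $\nu\subset\Gamma\cap B(p,m)$ with $|\nu|\le n^{2d}$ is at most $\exp(Cn^{2d}\log n)$.
We can therefore fix orthonormal neutral vectors $\mu_\nu$ on $M$, one for each such $\nu$.

Let $T\subset\Lambda$ be a finite set of integer total spin that contains all sites of $B(p,n^3/2)$, except possibly some of the $k_i$.
For each such $T$ we fix a neutral unit vector $\phi_T$ on $T\setminus M$ such that
\begin{itemize}
\item each bond contained in $T\setminus F$ is in its singlet state, and
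\item the total spin of $F$ takes its maximal value $\sum_{x\in F}S_x\le Cn^{2d}$.
\end{itemize}
To see that $\phi_T$ exists, recall that a tensor product of spins contains a singlet if their sum is an integer and none of them exceeds the sum of the others.
Apply this to the maximal multiplet of $F$ together with the sites of $T$ outside $F$, $M$, and the above bonds.
There are at least $cn^{3d}$ such sites, so the condition holds.
The resulting nonzero space of singlets is $\Theta$-invariant.

\paragraph*{Step 2: Markers}
Let $\xi\subset\Gamma$.
The \emph{name} of $g\in\Gamma$ is $\nu_g=g^{-1}(\xi\cap B(g,m))$.
Fix a total order on the possible names.
A \emph{center} is a point $g\in\xi$ such that $B(g,n^3)$ contains no other point of $\xi$.
We call $\xi$ \emph{regular at} $g$ if
\begin{itemize}
\item[(R1)] $B(g,m/2)$ contains a center,
\item[(R2)] $|\nu_g|\le n^{2d}$, and
\item[(R3)] $\nu_g\ne\nu_{g'}$ whenever $0<|g-g'|\le3m$.
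\end{itemize}
This depends only on $\xi\cap B(g,4m)$.
We call $\xi$ regular in a ball if it is regular at every $g$ in that ball.

Under the measure $\bbP$, each $g$ belongs to $\xi$ independently with probability $\theta=n^{-3d}$.
Then
\begin{equation}
\bbP(\xi\text{ is not regular at }g)\le Ce^{-cn^d}.
\label{e:rare}
\end{equation}
For (R1), note that $B(g,m/2)$ contains $cn^d$ disjoint balls of radius $2n^3$.
Independently, and with probability at least $c$, each of them contains exactly one point of $\xi$ and this point lies in the concentric ball of radius $n^3$.
Such a point is a center.
For (R2), use the Chernoff bound and $\bbE|\nu_g|\le Cn^d$.
For (R3), fix $g'\ne g$.
Among the pairs $\{ga,g'a\}$ with $a\in\Gamma\cap B(p,m)$ there are $cm^d$ disjoint ones.
If $\nu_g=\nu_{g'}$, none of them has exactly one point in $\xi$.
This has probability at most $(1-\theta)^{cm^d}\le e^{-cn^d}$, and we sum over $g'$.

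\paragraph*{Step 3: Tiles}
Let $\xi$ be arbitrary.
The \emph{cell} $\cC_g$ of a center $g$ is the set of points $x\in B(g,m)$ such that $(|x-g|,\nu_g)$ strictly precedes $(|x-g'|,\nu_{g'})$ in lexicographic order for every other center $g'$.
Cells are disjoint.
The cell $\cC_g$ contains $B(g,n^3/2)$ and is determined by $\xi\cap B(g,3m)$.
If $\xi$ is regular in $B(x,m)$, then $x$ lies in a cell by (R1) and (R3).

For distinct centers, let $\sigma_{gg'}$ be the number of edges of $\cG$ between $\cC_g$ and $\cC_{g'}$, modulo $2$.
It vanishes unless $|g-g'|\le3m$, which leaves at most $Cn^d$ centers $g'$ for each $g$.
Each center $g$ lists the centers $g'$ with $\sigma_{gg'}=1$ and $\nu_g<\nu_{g'}$, in the order in which $g^{-1}g'$ appears in a fixed enumeration of $\Gamma$.
It gives the site $gk_i\in\cC_g$ to the $i$-th center on its list.
The \emph{tile} $T_g$ is $\cC_g\cap\Lambda$, minus the sites given away, plus the sites received.
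Tiles are disjoint and cover the same sites as the cells.
The tile $T_g$ lies in $B(g,4m)$ and is determined by $\xi\cap B(g,9m)$.

Call a center $g$ \emph{active} if $\xi$ is regular in $B(g,3m)$.
In that case every edge that leaves $\cC_g$ ends in another cell.
Summing $c_x\equiv\deg x$ over $\cC_g$ gives the coarse-grained index identity
\begin{equation}
\sum_{x\in\cC_g}c_x=\sum_{g'}\sigma_{gg'}\pmod2 .
\end{equation}
By (R3), each $g'$ with $\sigma_{gg'}=1$ either gives one half-odd spin to $g$ or receives one from it.
Hence \emph{the tile of an active center has integer total spin}.
This is the only place where we use that the arrangement is balanced.

For active $g$ we can thus define the neutral vector
\begin{equation}
\psi_g(\xi)=g\bigl(\mu_{\nu_g}\otimes\phi_{g^{-1}T_g}\bigr)
\end{equation}
on $T_g$.
Let $\Psi(\xi)$ be the product of these vectors over all active centers, with all other spins pointing up.
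The whole construction is covariant: $\Psi(\gamma\xi)=\gamma\Psi(\xi)$ for $\gamma\in\Gamma$.

\paragraph*{Step 4: Reading the markers from the spins}
We claim that there is a projection $P_g$ on the spins in $B(g,m)$ such that
\begin{equation}
P_g\Psi(\xi)=\mathbf 1[g\in\xi]\,\Psi(\xi)\qquad\text{whenever $\xi$ is regular in $B(g,4m)$.}
\label{e:read}
\end{equation}
Let $\xi$ and $\xi'$ be regular in $B(g,4m)$, with $g\in\xi$ and $g\notin\xi'$.
It suffices to show that the reduced states of $\Psi(\xi)$ and $\Psi(\xi')$ on $B(g,m)$ have orthogonal supports.
We then let $P_g$ project onto the span of the supports for all such $\xi$.

Take a center $a\in B(g,m/2)$ of $\xi$.
It is active.
If $a$ is also a center of $\xi'$, it is active there too and has a different name.
The two states of the memory $aM$ are then orthogonal.

Otherwise the point $a$ lies in the cell $\cC_{a'}$ of an active center $a'$ of $\xi'$, with $0<|a-a'|\le m/2$.
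The closed Voronoi region of $a'$ with respect to the centers of $\xi'$ is convex, and it contains both $a$ and $B(a',n^3/2)$.
It therefore contains the image of this ball under the homothety with center $a$ and ratio $n^{-2}$.
The image has radius $n/2$, and its center is within $n^2/2$ of $a$.
The concentric ball $\mathcal B'$ of radius $n/4$ thus lies in $\cC_{a'}\cap B(a,n^2)$.

Apply ($*$) to $\gamma=a'^{-1}a$ and $\mathcal B=a'^{-1}\mathcal B'$.
We obtain a bond $\beta$, disjoint from $F$, with $a'\beta\subset\cC_{a'}\cap aF$.
Only spare sites are given away, so $a'\beta\subset T_{a'}$, and this pair is a singlet in $\Psi(\xi')$.
Hence the projection onto the maximal total spin of $aF$ annihilates $\Psi(\xi')$.
It fixes $\Psi(\xi)$, and the claim follows.

\paragraph*{Step 5: The circuit}
On a torus of girth at least $100R$, we apply the above definitions to the periodic lift of $\xi$.
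Let $\ket\xi$ be the qubit basis state with ones exactly on $\xi$, and take the product vector
\begin{equation}
\Omega=\sum_\xi\sqrt{\bbP(\xi)}\,\ket\xi\otimes\ket{\text{all spins up}}.
\end{equation}
Let $W_g$ be the following gate, controlled by the qubits in $B(g,9m)$.
If $g$ is an active center, it applies a unitary on $T_g$ that maps the all-up vector to $\psi_g(\xi)$.
Otherwise it does nothing.
These gates commute because tiles are disjoint, and their product $W$ satisfies
\begin{equation}
W\Omega=\sum_\xi\sqrt{\bbP(\xi)}\,\ket\xi\otimes\Psi(\xi).
\label{e:W}
\end{equation}
Next put $D_g=1-P_g+P_gX_g$, where $X_g$ flips the qubit at $g$.
All our gates are supported in balls of radius $9m$.
By greedy coloring, each of the two families can be arranged in at most $Cm^d$ layers of disjoint gates.
Let $D$ be the product of the $D_g$ in such an arrangement, and put $U=DW$.
Its spread is at most $Cm^{d+1}\le R$.
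The gates $D_g$ need not commute, and $U$ need not have any symmetry.

\paragraph*{Step 6: Local expectation values}
Let $O$ be supported in $B(p,5R)$.
Let $D'$ be the product of the gates $D_g$ with $g\in B(p,6R)$, in the same order as in $D$.
The omitted gates lie outside the light cone of $O$, so $D^*OD=D'^*OD'$.
Let $\chi$ be the part of the sum \eqref{e:W} in which $\xi$ is regular in $B(p,7R)$.
By \eqref{e:rare}, $\|W\Omega-\chi\|^2\le CR^de^{-cn^d}$, which is less than $\varepsilon^2/4$ for large $n$.
By \eqref{e:read}, each term of $\chi$ satisfies
\begin{equation}
D'\bigl(\ket\xi\otimes\Psi(\xi)\bigr)=\ket{\xi\setminus B(p,6R)}\otimes\Psi(\xi),
\end{equation}
whatever the order of the gates.
Hence $\ip{U\Omega,OU\Omega}$ is within $\varepsilon\|O\|$ of $\Phi(O_0)$, where
\begin{equation}
\Phi(A)=\sum_{\xi,\xi'}\sqrt{\bbP(\xi)\bbP(\xi')}\,\ip{\Psi(\xi),A\Psi(\xi')}.
\label{e:Phi}
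\end{equation}
The sum runs over the pairs that are regular in $B(p,7R)$ and agree outside $B(p,6R)$.

Fix such a pair, and call a tile \emph{inner} if its center lies in $B(p,13R/2)$.
Such centers are active.
The inner tiles of $\xi$ and of $\xi'$ have the same union.
Indeed, a site in $B(p,6R+13m)$ belongs to an inner tile in both configurations.
For any other site $x$, the center of the tile containing it, if there is one, is determined by the markers in $B(x,13m)$, where $\xi$ and $\xi'$ agree.
The tiles that are not inner, and their states, are the same for $\xi$ and $\xi'$.

We may therefore replace each $\Psi$ in \eqref{e:Phi} by the product of the vectors $\psi_g$ over its inner tiles.
These products are neutral, which proves (i).
They depend only on the markers in $B(p,8R)$, and summing over the other markers gives the factor $1$.
So $\Phi$ does not depend on the torus.
The same computation applies around any $g\in\Gamma$.
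By covariance and the invariance of $\bbP$, it gives $\Phi(O_0)$ for the operator $g(O)$.
This proves (ii).~\qedm

\pf{Proof of Lemma~\ref{L:cyl}}
We use two published results.
First, a state of a periodic finite-range chain that satisfies \eqref{e:gap} is pure and split \cite[Corollary~3.2]{Matsui}; see also \cite[Theorem~2.4]{Tasaki}.
Second, let a pure split state of a chain be invariant under the group $\bbZ_2\times\bbZ_2$ of spin rotations by $\pi$.
If it is translation invariant, each site has integer total spin.
If it is invariant under reflection about a site, that site has integer total spin \cite{OTT}.
A site may here consist of several spins.

Let $d=2$.
Take independent vectors $v,w\in L$ and a large odd integer $k$.
By (F2), the ground state on $\bbR^2/(kv\bbZ+Nw\bbZ)$ is invariant under every symmetry that acts on this torus.
A weak-$*$ limit point as $N\to\infty$ is a state on a cylinder that satisfies \eqref{e:gap}.
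We regard the cylinder as a chain, so this state is pure and split.

If $v,w$ is a basis of $L$, a site of the chain consists of $k$ primitive cells.
This proves the first part of (a).
For $pg$, let $w$ be parallel to the glide axes and let $v$ be a shortest perpendicular lattice vector.
The primitive glide then acts as the translation of a chain in which each site contains $k$ points of each $\Gamma$-orbit.
This proves the second part.

For (b), let $v$ be a shortest lattice vector along the mirror, and let $w$ be perpendicular to it.
Group the spins according to their signed distance from the mirror.
The mirror becomes a reflection of the chain, and the central site consists of $k$ periods of the mirror line.
For $d=1$, apply the same two results to the state in (F1).~\qedm

\section{Discussion}
We have shown that a symmetric solution of the edge-index equation \eqref{e:div} is all that is needed for a featureless paramagnet, however small the spins are.
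In particular, no Lieb-Schultz-Mattis type theorem can hold for a balanced arrangement, in any dimension and for any subgroup of $G\times\Gamma$.
This includes the symmetry groups of magnets with spin-orbit coupling.

The interactions that we construct have a very large range and involve many spins.
Our theorem says nothing about nearest-neighbor models, or about the gaps of the particular parent Hamiltonians of \cite{JZ,Kim}.
We have not treated necessity for $d\ge3$.
Nor have we treated internal symmetry groups with other cohomology groups, for which the tiles may need to exchange a projective class that no set of physical sites carries.

\appendix
\section{Stability with arbitrary local dimensions}
\label{a:stab}
We use the following standard facts \cite{BMNS,NSY}.
Their constants do not depend on the local dimensions, and they remain valid when a spectator system is attached.
\begin{itemize}
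\item[(Q1)] Let $O$ be supported in a set $X$ of sites. If $\cU$ is quasi-local, then $\cU^*O\cU$ and $\cU O\cU^*$ are within $C_q|X|\,\|O\|r^{-q}$ of operators supported within distance $r$ of $X$. The dynamics $\tau_u$ of a finite-range Hamiltonian $H$ with bounded terms obeys $\|[\tau_u(O),O']\|\le C|X|\,\|O\|\,\|O'\|e^{C|u|-r}$ if $O'$ is supported at distance $r$ from $X$.
\item[(Q2)] For $\Delta>0$ there are bounded real functions $f$ and $w$, decaying faster than any power, with $\int f=1$ and the following properties. The maps $\cF=\int f(u)\tau_u\,du$ and $\cI=\int w(u)\tau_u\,du$ send local operators to localized ones, and $\cF(O)=O+\cI(i[H,O])$. If $H$ has a non-degenerate ground state with projection $P$ and gap at least $\Delta$, then $[\cF(O),P]=0$ for all $O$. Along a smooth family of such Hamiltonians, $\dot P=i[\cI(\dot H),P]$.
\end{itemize}
Part (i) of Lemma~\ref{L:stab} is a variant of known stability theorems \cite{Y,BHM,MZ,DS}, and we follow the method of \cite{MZ,DS}.
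The local resetting used for part (ii) is in the spirit of \cite{BDDF}.
In the proof, $C$ and $C_q$ depend only on $\kappa$, $d$, and $q$.

\pf{Proof of Lemma~\ref{L:stab} (i)}
Let $1-\hat Q_j$ project the sites of $B(j,\kappa)$ onto $\Omega$, and put $k_j=\hat Q_j(h_j+\delta)\hat Q_j$.
By \eqref{e:hyp},
\begin{equation}
k_j\ge Q_j,\qquad k_j\Omega=0,\qquad\|h_j-k_j\|\le\eta:=2\sqrt{\kappa\delta}+\delta .
\end{equation}
Put $h_j(t)=k_j+t(h_j-k_j)$ and $H(t)=\sum_jh_j(t)$.
Then $H(0)$ has the non-degenerate ground state $\Omega$, with gap at least $1$.
Suppose that the gap is at least $1/2$ on $[0,t]$, and use (Q2) with $\Delta=1/2$.
The ground state of $H(t)$ is then $V(t)\Omega$, where $\dot V=i\cI_t(\dot H)V$ and $V(0)=1$.
The unitary $V(t)$ is quasi-local.

The operator $y_j(t)=V(t)^*\cF_t(h_j(t))V(t)$ is self-adjoint, is localized at $j$, and has $\Omega$ as an eigenvector.
Moreover $\sum_jy_j(t)=V(t)^*H(t)V(t)$ and $y_j(0)\Omega=0$.
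Up to conjugation by $V$, the derivative of $y_j$ consists of $\cF_t(h_j-k_j)$ and two further terms.
One comes from $\dot V$ and the other from Duhamel's formula for $\tau$.
Both are integrals of $\sum_i[\tau_u(h_i-k_i),\tau_{u'}(h_j(t))]$ against rapidly decaying weights.
By (Q1) this sum has norm at most $C\eta(1+|u-u'|)^d$.
Hence
\begin{equation}
v_j=y_j(t)-y_j(0)-\ip{\Omega,y_j(t)\Omega}
\end{equation}
satisfies $v_j\Omega=0$ and $\|v_j\|\le C\eta$.

Let $\bbE_r$ take the expectation value in $\Omega$ outside $B(j,r)$, and let $\bbE_{-1}=0$.
Then $v_j=\sum_{r\ge0}v_{j,r}$, where $v_{j,r}=(\bbE_r-\bbE_{r-1})v_j$.
Each $v_{j,r}$ is self-adjoint, is supported in $B(j,r)$, and annihilates $\Omega$.
Therefore
\begin{equation}
\pm v_{j,r}\le\|v_{j,r}\|\sum_{i\in B(j,r)}Q_i,\qquad\|v_{j,r}\|\le\min\{C\eta,\,C_q(1+r)^{-q}\}.
\label{e:vjr}
\end{equation}
A ball of radius $r$ contains at most $(2r+1)^d$ points of $J$.
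So for small $\delta$ we have
\begin{equation}
\sum_{(j,r):\,i\in B(j,r)}\|v_{j,r}\|\le\frac14\qquad\text{for all }i .
\label{e:quarter}
\end{equation}
Up to an additive constant, $V(t)^*H(t)V(t)$ equals
\begin{equation}
K=\sum_jk_j+\sum_{j,r}v_{j,r}\ge\frac34\sum_jQ_j ,
\label{e:K}
\end{equation}
and $K\Omega=0$.
Thus the gap at $t$ is in fact at least $3/4$.
By continuity of the eigenvalues the argument extends to $t=1$, and we put $V=V(1)$.~\qedm

\pf{Proof of Lemma~\ref{L:stab} (ii)}
Suppose that the statement fails.
Then there is a sequence of counterexamples with fixed $r_0,\zeta$ and with $r'\to\infty$.
Put $\tilde\rho=\rho(V\cdot V^*)$, $n_i=\tilde\rho(Q_i)$, and $N(r)=\sum_{i\in B(z,r)}n_i\le(2r+1)^d$.
Passing to a subsequence, we may assume that $N(r)$ converges to a limit $N_\infty(r)$ for every integer $r\ge0$.

Fix $r$, and write $B=B(z,r)$.
Let $\tilde\rho'$ be obtained from $\tilde\rho$ by resetting the sites of $B$ to $\Omega$.
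The Kraus operators of this channel form a column $A$ with $A^*A=1$.
With $\tilde A=VAV^*$ we have
\begin{equation}
\tilde\rho'(K)-\tilde\rho(K)=\rho(\tilde A^*[H,\tilde A]).
\end{equation}
By (Q1), $\tilde A$ is a column supported in $B(z,r')$ plus a sum of columns supported in $B(z,u)$, with $u=r'+1,r'+2,\ldots$, whose norms decay faster than any power of $u$.
Commuting such a piece with $H$ costs a factor of at most $Cu^d$.
The hypothesis on $\rho$ therefore gives $\tilde\rho'(K)-\tilde\rho(K)\ge-o(1)$.

Write $K_X$ for a term of \eqref{e:K} with supporting ball $X$.
Only the terms with $X\cap B\ne\emptyset$ contribute to the last difference.
For these, $\tilde\rho'(K_X)\le\|K_X\|\sum_{i\in X\setminus B}n_i$.
We bound $\tilde\rho(K_X)$ from below by $k_j\ge Q_j$, \eqref{e:vjr}, and \eqref{e:quarter}.
This gives
\begin{align}
\tfrac34N(r)&\le2\sum_{i\notin B}n_i\sum_{X\ni i,\ X\cap B\ne\emptyset}\|K_X\|+o(1)\notag\\
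&\le C\sum_{u\ge1}u^{-d-3}\bigl(N(r+u)-N(r)\bigr)+o(1),
\end{align}
where $C$ is independent of $r$.
By dominated convergence, $N_\infty$ satisfies the final bound without the error term.

Suppose that $N_\infty$ is not identically zero.
For $\ell\ge1$, choose $r$ to maximize $N_\infty(r)/(r+\ell)^{d+1}$.
Then $N_\infty(r)>0$ and $N_\infty(r+u)\le(1+u/\ell)^{d+1}N_\infty(r)$, so that
\begin{equation}
\frac34\le C\sum_{u\ge1}u^{-d-3}\bigl((1+u/\ell)^{d+1}-1\bigr).
\end{equation}
This is false for large $\ell$.
Hence $N_\infty=0$, and on each fixed ball $\tilde\rho$ approaches the state $\Omega$ in norm.
Applying (Q1) to $V^*OV$ now contradicts the choice of the sequence.~\qedm

\section{A half-odd spin at a rotation center}
\label{a:rot}
We create a pair of $2\pi$-fluxes by the method of \cite{H,BBDF} and compute its rotation eigenvalue in two ways.
Such eigenvalues have been used to detect symmetry fractionalization \cite{QF,ZLV}.
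The sign \eqref{e:sign} is a planar analogue of the one in \cite[Appendix~B]{OTT}.

\pf{Proof of Lemma~\ref{L:rot}}
Suppose that $x\mapsto-x$ belongs to $\Gamma$ and that $c_0=1$.
Let $r\to\infty$, and work on a torus $\bbR^2/NL$ of girth between $100r$ and $200r$.
We write $\approx$ for equality up to an error that tends to zero.
Let $\psi=\psi_\bbT\otimes\ket{0\cdots0}=\cU\Omega$.
Let $\sR$ be the spatial $\pi$-rotation combined with the spin rotation by $\pi$ about the first axis.
Choose its phase so that $\sR\psi=\psi$.
Since $\sR^2$ is a scalar, $\sR^2=1$.

Put $D=B(0,4r)$ and $A=\{x\in D:\ x_2>0,\text{ or }x_2=0<x_1\}$.
Write $M_X=\sum_{x\in X}S_x^{(3)}$ and $Z=(M_A-M_{-A})/2$.
Then
\begin{equation}
\sR Z\sR=Z,\qquad\sR M_D\sR=-M_D,\qquad e^{2\pi iM_D}=-1 .
\end{equation}
By (Q2), $\psi$ is an eigenvector of $Z+K$, where $K=\sum_gK_g$ and $K_g=\cI(i[g(h),Z])$.
The operator $K_g$ is localized at $g$ and commutes with the total $S^{(3)}$.
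It vanishes unless $g$ is within a bounded distance of $\partial D$ or of the horizontal diameter of $D$.
Let $K'$ be the sum of the $K_g$ with $|g|\le r$, each truncated to $B(g,\sqrt r)$ by the normalized partial trace.
Then $K'$ commutes with $\sR$ and with $M_D$.
Hence the quasi-local unitary $Y=e^{\pi iM_D}e^{2\pi i(Z+K')}$ satisfies
\begin{equation}
\sR Y\sR=-Y .
\label{e:sign}
\end{equation}
Since $Z+M_D/2=M_A+S^{(3)}_0/2$, and each $e^{2\pi iS^{(3)}_x}$ is a scalar, $Y$ is supported within $2\sqrt r$ of the segment joining $\pm(r,0)$.

Let $B_\pm=B(\pm(r,0),r/10)$, and let $O$ be supported in $B(x,r/100)$ with $x\notin B_+\cup B_-$.
We claim that
\begin{equation}
|\ip{Y\psi,OY\psi}-\ip{\psi,O\psi}|\le C_qr^{-q}\|O\|\qquad\text{for all }q .
\label{e:invis}
\end{equation}
This is clear if $B(x,r/100)$ misses the support of $Y$.
Otherwise this ball lies in $B(0,0.95r)$.
Duhamel's formula and (Q1) then allow us to replace $K'$ by $K$ in $Y^*OY$, with an error of the stated size.
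Conjugation of $O$ by $e^{\pi iM_D}$ is a global spin rotation, and $\psi$ is an eigenvector of $Z+K$.
This proves \eqref{e:invis}.

Put $\chi=\cU^*Y\cU\Omega$.
Apply \eqref{e:invis} to local approximations of $\cU\ket{\Omega_x}\bra{\Omega_x}\cU^*$, and sum over the $O(r^2)$ sites outside $B_+\cup B_-$.
We find that $\chi\approx\chi_0\otimes\Omega_{\rm rest}$, where $\chi_0$ is a unit vector on $B_+\cup B_-$.
By (Q1), connected correlations in $\chi$ between operators of norm one on $B_+$ and on $B_-$ tend to zero uniformly.
The projections onto a set of Schmidt vectors of $\chi_0$ with total weight $\alpha$ have connected correlation $\alpha(1-\alpha)$.
Hence the largest Schmidt weight tends to $1$.

It follows that $\chi\approx a_+a_-\Omega$ for unitaries $a_\pm$ on $B_\pm$.
Thus $Y\psi\approx u_+u_-\psi$, where $u_\pm=\cU a_\pm\cU^*$.
Put $\bar u_\pm=\sR u_\pm\sR$.
Up to vanishing errors, $u_\pm$ and $\bar u_\mp$ are supported in $B(\pm(r,0),r/5)$, and $\psi$ has no correlations between these two balls.
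By \eqref{e:sign},
\begin{equation}
-1=\ip{Y\psi,\sR Y\psi}\approx\ip{\psi,u_-^*\bar u_+\psi}\,\ip{\psi,u_+^*\bar u_-\psi}=\bigl|\ip{\psi,u_+^*\bar u_-\psi}\bigr|^2 ,
\end{equation}
where the last step uses $\sR\psi=\psi$ and $\sR^2=1$.
This is a contradiction.~\qedm

\end{document}
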